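\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\esc}{\operatorname{esc}}
\newcommand{\at}{{\mathrm{d}}}
\numberwithin{equation}{section}

\title[Reconstruction of locally compact groups]{Reconstruction of locally compact groups from their group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the algebra $L^1(G)$, with no norm, order or involution specified, determines a second-countable locally compact group $G$ up to finite-index subgroups and compact kernels. For connected Lie groups we solve the isomorphism problem completely, by giving a necessary and sufficient condition for $L^1(G)\cong L^1(H)$. It follows that connected Lie groups with torsion-free centre are distinguished by their group algebras. We also obtain explicit complete invariants for compact connected Lie groups.
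\end{abstract}

\maketitle

\section{Introduction}

The isomorphism problem for group algebras asks how two locally compact groups $G$ and $H$ are related when $L^1(G)$ and $L^1(H)$ are isomorphic algebras. It goes back at least to Helson \cite{Hel} and Rudin \cite{Rud58}, and for abelian groups it was solved by Cohen \cite{Coh}, following Beurling and Helson \cite{BH}. For nonabelian groups, the general results in the literature place a restriction on the isomorphism. Wendel \cite{Wen} proved that $G\cong H$ if the isomorphism is contractive. Kalton and Wood \cite{KW} reached the same conclusion when its norm is less than $1.246$, or less than $\sqrt2$ for connected groups. Later work on homomorphisms and on other convolution algebras also imposes conditions of norm or order; see \cite{KSSY} for the history and \cite{GR,GT} for recent results.

In this paper we allow arbitrary algebra isomorphisms. We show that if $G$ and $H$ are second countable and $L^1(G)\cong L^1(H)$, then $G$ and $H$ become isomorphic after passing to open subgroups of finite index and dividing by compact normal subgroups (Theorem~\ref{thm:main}). For connected Lie groups we give an exact answer (Theorem~\ref{thm:Lie}). Characters of finite central subgroups cut $L^1(G)$ into twisted group algebras, and $L^1(G)\cong L^1(H)$ precisely when the two algebras can be cut into finitely many pieces whose underlying central extensions match. For a class of groups $H$ that includes the simply connected nilpotent Lie groups and $\mathrm{PGL}_n(k)$ over any local field, we show that no other second-countable group has the same group algebra. When such an $H$ has trivial centre, every isomorphism onto $L^1(H)$ is an isometric one followed by conjugation by an invertible measure (Theorem~\ref{thm:rigid}).

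Part of our method resembles an idea of Ara, Bosa, Hazrat and Sims \cite{ABHS}, who built on work of Kumjian and Renault to recover a groupoid from a graded ring with a distinguished diagonal. Having no involution, they treat a normaliser as one of a pair of elements that together conjugate the diagonal into itself. They then show that a homogeneous normaliser is supported on a bisection when the neutral component is small. A group algebra comes with no useful diagonal, so we construct diagonals from the behaviour at infinity of the measures to which the isomorphism sends the points of $G$. The main analytic step, Proposition~\ref{prp:resolution}, writes the identity as a finite sum of products of homogeneous normalising pairs. An analogous support argument then applies, with cosets in place of bisections. We use this construction twice, once for the given topology of $H$ and once for the discrete topology.

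Several ingredients have precedents elsewhere. The limiting procedure in Lemma~\ref{lem:limit} is a form of Lions's concentration-compactness \cite{Lio}. Minimising a norm over weak$^*$ limits is the device behind the It\^o--Amemiya proof of Cohen's idempotent theorem \cite{IA}, and atomic parts of operators on $L^1$ were exploited by Kalton \cite{Kal}. The principle that a group of units with large coefficients must come from the underlying group appears, for von Neumann algebras of discrete groups, in the work of Ioana, Popa and Vaes \cite{IPV}. The reduction to a central free abelian subgroup in Proposition~\ref{prp:subgroup} resembles Fujiwara and Kapovich's analysis of quasihomomorphisms \cite{FK}. For compact semisimple groups, the fact that $L^1(G)$ determines the Lie algebra already follows from Larsen's theorem on representation degrees \cite{Lar}.

\section{Preliminaries}

\subsection{Measures and tightness}
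Let $H$ be a locally compact group and $M(H)$ its measure algebra. We write convolution as juxtaposition and identify $h\in H$ with its point mass. For a closed subgroup $K$, we identify $M(K)$ with the measures concentrated on $K$.

We write $H_\at$ for $H$ with the discrete topology, and $x^\at$ for the atomic part of $x\in M(H)$. The continuous measures form an ideal $M_c(H)$, so $x\mapsto x^\at$ is a contractive unital homomorphism onto $M(H_\at)=\ell^1(H_\at)$.

A set $S\subseteq M(H)$ is \emph{tight} if it is bounded and for each $\varepsilon>0$ there is a compact $C\subseteq H$ with $|x|(H\setminus C)<\varepsilon$ for all $x\in S$. Finite sets of measures and relatively compact subsets of $H$ are tight, and so are sums and products of two tight sets. If $H$ is discrete, tight means relatively compact in $\ell^1(H)$. By cutting measures down to compact sets, we obtain the following.
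\begin{itemize}
\item[(T1)] If $S$ and $S'$ are tight and $\inf_{x\in S}\|x\|>0$, then the set of $h\in H$ such that $hS$ or $Sh$ meets $S'$ is relatively compact.
\item[(T2)] If $S$ is tight and $f\in L^1(H)$, then $Sf$ is relatively compact in $L^1(H)$.
\end{itemize}

When $H$ is second countable, we give $M(H)$ its weak$^*$ Borel structure. The norm, convolution and the function $(x,h)\mapsto x(\{h\})$ are Borel. Hence so is $x\mapsto x^\at$, since $x^\at$ is the restriction of $x$ to $\{h:x(\{h\})\ne0\}$. Recall from \cite{Kec} that an analytic subgroup of finite index in a Polish group is open, and that a homomorphism of Polish groups with Borel graph is continuous.

\subsection{Isomorphisms of group algebras}
Let $G$ and $H$ be second countable, and let $\Phi:L^1(G)\to L^1(H)$ be an isomorphism of complex algebras. Group algebras are semisimple, so $\Phi$ is bounded \cite{Joh}. Since $M(G)$ is the multiplier algebra of $L^1(G)$ \cite{Wen}, $\Phi$ extends to a bounded isomorphism $M(G)\to M(H)$, which we also call $\Phi$. The map $g\mapsto\Phi(g)$ is weak$^*$ continuous, and
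\begin{equation}\label{eq:integral}
\int_H\varphi\,d\Phi(\mu)=\int_G\Big(\int_H\varphi\,d\Phi(g)\Big)\,d\mu(g)
\end{equation}
for $\mu\in M(G)$ and bounded Borel $\varphi$. For $\varphi\in C_0(H)$, this follows by applying $\Phi$ to the identity $\mu f=\int gf\,d\mu(g)$ in $L^1(G)$. The monotone class theorem gives the general case.

We shall use Wendel's theorem \cite{Wen} in this form: if $\|\Phi\|\le1$, then $\Phi$ is isometric and $G\cong H$ as topological groups.

\subsection{Basic idempotents}
For a finite central subgroup $N$ of $H$ and $\chi\in\widehat N$, put
\[
p_\chi=\frac1{|N|}\sum_{n\in N}\overline{\chi(n)}\,n .
\]
We call these central idempotents \emph{basic}. A \emph{partition} for $H$ is a finite family of mutually orthogonal basic idempotents with sum $1$. For $p=p_\chi$, the group
\[
H(p):=\{\lambda hp:\lambda\in\T,\ h\in H\}\cong(\T\times H)/\{(\overline{\chi(n)},n):n\in N\}
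\]
is a locally compact central extension of $H/N$ by $\T$. We write $G(q)\cong_\T H(p)$ if there is an isomorphism of topological groups that is the identity on $\T$. The formula $F(\lambda hp)=\bar\lambda f(h)$ identifies $pL^1(H)$ with the $^*$-algebra of integrable functions $F$ on $H(p)$ satisfying $F(\lambda x)=\bar\lambda F(x)$. So $G(q)\cong_\T H(p)$ implies that $qL^1(G)$ and $pL^1(H)$ are $^*$-isomorphic.

We need two cases of Cohen's homomorphism theorem.

\begin{theorem}[{\cite{BH,Coh}; see \cite[Chapter~4]{Rud62}}]\label{thm:Cohen}
Let $Z$ be a locally compact abelian group, $\Lambda$ a group, and $c:\Lambda\to M(Z)$ a bounded multiplicative map.
\begin{enumerate}
\item If $\widehat Z$ is connected and $c\ne0$, then $c(\Lambda)\subseteq\T Z$.
\item If $Z$ is discrete, then for every sufficiently large finite subgroup $N\le Z$ and every $\chi\in\widehat N$, the map $p_\chi c$ is zero or takes values in $\T Zp_\chi$.
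\end{enumerate}
\end{theorem}

Indeed, $c$ defines a homomorphism from $\ell^1(\Lambda/[\Lambda,\Lambda])$ to $M(Z)$, which Cohen's theorem describes by a piecewise affine map on a member of the open coset ring of $\widehat Z$. In (1) there is only one piece. In (2) the group $\widehat Z$ is compact, so the pieces may be taken to be cosets of one open subgroup $N^\perp$.

\section{Reconstructing the group}

This section is devoted to the following two theorems, whose proofs are completed in Section~\ref{sec:proofs}.

\begin{theorem}\label{thm:main}
Let $G$ and $H$ be second-countable locally compact groups such that $L^1(G)\cong L^1(H)$ as complex algebras. Then there are open subgroups $G_0\le G$ and $H_0\le H$ of finite index, a compact normal subgroup $L$ of $G_0$, and a finite normal subgroup $N$ of $H_0$, such that $G_0/L\cong H_0/N$ as topological groups.
\end{theorem}

\begin{theorem}\label{thm:Lie}
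For connected Lie groups $G$ and $H$, the following are equivalent.
\begin{enumerate}
\item $L^1(G)\cong L^1(H)$ as complex algebras.
\item $L^1(G)\cong L^1(H)$ as $^*$-algebras.
\item There are partitions $q_1,\dots,q_r$ for $G$ and $p_1,\dots,p_r$ for $H$ such that $G(q_j)\cong_\T H(p_j)$ for every $j$.
\end{enumerate}
\end{theorem}

\subsection{Normalising pairs}
Until Section~\ref{sec:iso}, $G$ is any group and $H$ is any locally compact group, with no countability assumption. We fix a homomorphism $g\mapsto u_g$ from $G$ to the invertible elements of $M(H)$ such that $R:=\sup_g\|u_g\|<\infty$.

For arbitrary maps $\theta,\theta':G\to H$, put
\[
D(\theta',\theta)=\big\{x\in M(H):\{\theta'(g)x\theta(g)^{-1}:g\in G\}\text{ is tight}\big\}.
\]
We call the algebra $D_\theta:=D(\theta,\theta)$ the \emph{diagonal} of $\theta$. Write $\theta'\sim\theta$ if there is $h\in H$ such that $\{\theta'(g)h\theta(g)^{-1}:g\in G\}$ is relatively compact. In that case
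\begin{equation}\label{eq:equivalent}
D(\theta',\theta)=hD_\theta\qquad\text{and}\qquad D_{\theta'}=hD_\theta h^{-1}.
\end{equation}
For $s\in G$, put $\theta^s(g)=\theta(gs)$. This defines an action of $G$ that respects the equivalence relation $\sim$, and $D_{\theta^s}=D_\theta$.

\begin{definition}
A \emph{normalising pair of degree $\theta$} is a pair $(a,b)$ of nonzero measures such that
\[
\{u_ga\theta(g)^{-1}:g\in G\}\quad\text{and}\quad\{\theta(g)bu_g^{-1}:g\in G\}
\]
are tight. A \emph{resolution} for $u$ is a finite family of normalising pairs $(a_i,b_i)$, of degrees $\theta_i$, such that $\sum_ia_ib_i=1$ and such that $\theta_i=\theta_j$ whenever $\theta_i\sim\theta_j$. A maximal set of indices with the same degree is called a \emph{block}.
\end{definition}

To explain the name, let $D_u$ be the algebra of measures $x$ for which $\{u_gxu_g^{-1}:g\in G\}$ is tight. A normalising pair satisfies $aD_\theta b\subseteq D_u$ and $bD_ua\subseteq D_\theta$, which is the analogue of condition (N) in \cite{ABHS}. Since products of tight sets are tight, a resolution also satisfies
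\begin{equation}\label{eq:degree}
b_iu_sa_j\in D(\theta_i,\theta_j^s)\qquad\text{for all }s\in G.
\end{equation}

\begin{proposition}\label{prp:resolution}
There exists a resolution for $u$.
\end{proposition}

We obtain it by minimising over countable decompositions of the identity. Put $w_g(a,b)=\|u_ga\|+\|bu_g^{-1}\|$. A \emph{frame} is a family $\mathbf x=(a_i,b_i)_{i\in\mathbb N}$ of pairs of measures, possibly zero, such that
\[
\sum_iw_g(a_i,b_i)\le2R\quad\text{for all }g\in G,\qquad\text{and}\qquad\sum_ia_ib_i=1 .
\]
Its \emph{energy} is $E(\mathbf x)=\sup_g\sum_iw_g(a_i,b_i)^2$. The single pair $(1,1)$ gives a frame. If $\mathbf x$ is a frame and $s\in G$, then $(u_sa_i,b_iu_s^{-1})_i$ is a frame of the same energy.

Let $\mathbf x^n=(a^n_i,b^n_i)_i$ be frames, where $n$ ranges over a set carrying an ultrafilter $\omega$. An \emph{address} is a family $\alpha=(i_n,h_n)_n$ in $\mathbb N\times H$. It \emph{lies over} the class of $(i_n)$ modulo $\omega$. Two addresses are \emph{equivalent} if they lie over the same class and $h'_nh_n^{-1}$ belongs to a fixed compact set for $\omega$-almost all $n$. Choose a set $A$ of representatives for the equivalence classes. For $\alpha\in A$, define weak$^*$ limits
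\[
a_\alpha=\lim_\omega a^n_{i_n}h_n^{-1},\qquad b_\alpha=\lim_\omega h_nb^n_{i_n}.
\]

\begin{lemma}\label{lem:limit}
For every family $(i_n)$ and every $g\in G$,
\begin{equation}\label{eq:Fatou}
\sum_{\alpha\in A\text{ over }(i_n)}w_g(a_\alpha,b_\alpha)\le\lim_\omega w_g(a^n_{i_n},b^n_{i_n}).
\end{equation}
The nonzero pairs $(a_\alpha,b_\alpha)$ form a frame of energy at most $\lim_\omega E(\mathbf x^n)$.
\end{lemma}

\begin{proof}
Multiplication by a fixed measure is weak$^*$ continuous, and the norm of a measure is computed by testing against $C_c(H)$. If two inequivalent addresses lie over the same class and $C$ is compact, then $Ch_n\cap Ch_n'=\emptyset$ for $\omega$-almost all $n$. These facts give \eqref{eq:Fatou}. Finitely many distinct classes $(i_n)$ take distinct values for $\omega$-almost all $n$. So \eqref{eq:Fatou} yields
\[
\sum_{\alpha\in A}w_g(a_\alpha,b_\alpha)\le2R,\qquad\sum_{\alpha\in A}w_g(a_\alpha,b_\alpha)^2\le\lim_\omega E(\mathbf x^n).
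\]
In particular, only countably many pairs are nonzero.

It remains to show that $\sum_\alpha a_\alpha b_\alpha=1$. Fix $\varepsilon>0$ and $\varphi\in C_c(H)$ with $|\varphi|\le1$, supported in a compact symmetric neighbourhood $V$ of $1$. For each $n$,
\begin{equation}\label{eq:pairing}
\varphi(1)=\sum_i\iint\varphi(xy)\,da^n_i(x)\,db^n_i(y).
\end{equation}
Call $(i,h)$ \emph{heavy} for $n$ if $|a^n_i|(Vh)>\varepsilon$. The inner integral in \eqref{eq:pairing} has modulus at most $\varepsilon$ unless $(i,y^{-1})$ is heavy. A maximal family of heavy pairs for which the sets $\{i\}\times Vh$ are disjoint has at most $2R/\varepsilon$ members, and the corresponding sets $\{i\}\times V^2h$ contain all heavy pairs. Hence there are a finite $J\subseteq A$ and a compact $C\subseteq H$ such that, for $\omega$-almost all $n$, every heavy pair lies in $\bigcup_{\alpha\in J}\{i^\alpha_n\}\times Ch^\alpha_n$. This remains true when $J$ is enlarged.

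Take $\psi\in C_c(H)$ with $0\le\psi\le1$ and $\psi=1$ on $C^{-1}$. For $\omega$-almost all $n$, the functions $\psi(h^\alpha_ny)$ on $\{i_n^\alpha\}\times H$, for $\alpha\in J$, have disjoint supports, and their sum is $1$ whenever $(i,y^{-1})$ is heavy. Inserting this sum in \eqref{eq:pairing} changes the right side by at most $2R\varepsilon$. The function $\varphi(xy)\psi(y)$ belongs to $C_c(H\times H)$. So we may translate the variables and pass to the limit along $\omega$, obtaining
\[
\Big|\varphi(1)-\sum_{\alpha\in J}\iint\varphi(xy)\psi(y)\,da_\alpha(x)\,db_\alpha(y)\Big|\le2R\varepsilon .
\]
Now let $\psi$ increase to $1$, then $J$ increase to $A$, and then $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:resolution}]
Applying Lemma~\ref{lem:limit} to a minimising sequence gives a frame $\mathbf x=(a_i,b_i)_i$ of least energy. Fix a member $(a,b)=(a_j,b_j)\ne(0,0)$, and define positive measures
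\[
\rho_g(W)=|u_ga|(W)+|bu_g^{-1}|(W^{-1}).
\]
We claim that for every $\varepsilon>0$ there is a compact set $C_\varepsilon$ such that each $\rho_g$ has mass less than $\varepsilon$ outside some translate $C_\varepsilon h$.

Suppose that this fails for some $\varepsilon$. For each compact $C$, choose $g_C$ with $\rho_{g_C}(H\setminus Ch)\ge\varepsilon$ for all $h\in H$. Let $\omega$ be an ultrafilter on the directed set of compact subsets of $H$ that contains all tails. Let $\mathbf y$ be the frame that Lemma~\ref{lem:limit} produces from the frames $(u_{g_C}a_i,b_iu_{g_C}^{-1})_i$.

For a bounded family $(x_C)$ of measures, define its escaping mass by
\[
\esc(x_C)=\inf_{V\text{ compact}}\lim_\omega|x_C|(H\setminus V).
\]
Testing against $C_c(H)$ shows that the weak$^*$ limit satisfies
\[
\big\|\lim_\omega x_C\big\|+\esc(x_C)\le\lim_\omega\|x_C\|.
\]
Splitting $x_C$ into its parts on and off $V$ shows that $\esc(vx_C)$ and $\esc(x_Cv)$ are at most $\|v\|\esc(x_C)$ for each fixed $v\in M(H)$.

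Let $\alpha=(j,h_C)_C$ be an address over the constant family $j$, and put $x_C=u_{g_C}ah_C^{-1}$ and $y_C=h_Cbu_{g_C}^{-1}$. By the choice of $g_C$, we have $\esc(x_C)+\esc(y_C)\ge\varepsilon$. Hence $\esc(u_gx_C)+\esc(y_Cu_g^{-1})\ge\varepsilon/R$ for every $g\in G$. Writing $W_g=\lim_\omega w_{gg_C}(a,b)$, we obtain
\[
0\le w_g(a_\alpha,b_\alpha)\le W_g-\varepsilon/R .
\]
With \eqref{eq:Fatou}, this gives
\[
\sum_{\alpha\in A\text{ over }j}w_g(a_\alpha,b_\alpha)^2\le(W_g-\varepsilon/R)W_g\le W_g^2-\varepsilon^2/R^2 .
\]
The gain does not depend on $g$. Using \eqref{eq:Fatou} for the remaining addresses, we find that $E(\mathbf y)\le E(\mathbf x)-\varepsilon^2/R^2$. This contradicts minimality and proves the claim.

Put $\varepsilon_0=w_1(a,b)/(2R)$, so that each $\rho_g$ has mass at least $2\varepsilon_0$. Choose $\theta_j(g)$ with $\rho_g(H\setminus C_{\varepsilon_0}\theta_j(g))<\varepsilon_0$. For $\varepsilon\le\varepsilon_0$, the translate $C_\varepsilon h$ provided by the claim must meet $C_{\varepsilon_0}\theta_j(g)$, and so it lies in $C_\varepsilon C_\varepsilon^{-1}C_{\varepsilon_0}\theta_j(g)$. Thus $\{u_ga_j\theta_j(g)^{-1}\}$ and $\{\theta_j(g)b_ju_g^{-1}\}$ are tight.

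Choose $n$ so that $t=\sum_{i\le n}a_ib_i$ satisfies $\|1-t\|\le1/(2R^2)$. The measures $u_gtu_g^{-1}$ form a tight set and lie within $1/2$ of $1$. By the Neumann series, their inverses also form a tight set. So the pairs $(a_i,b_it^{-1})$ with $i\le n$ and both entries nonzero are normalising pairs whose products sum to $1$. Finally, if $\{\theta(g)h\theta'(g)^{-1}\}$ is relatively compact, a pair $(a,b)$ of degree $\theta$ can be replaced by the pair $(ah,h^{-1}b)$ of degree $\theta'$. In this way we make equivalent degrees equal.
\end{proof}

\subsection{Supports of homogeneous measures}
The next lemma is our counterpart of the statement in \cite{ABHS} that homogeneous normalisers are supported on bisections.

\begin{lemma}\label{lem:support}
Suppose that $D_\theta=M(K)$ for a closed normal subgroup $K$ of $H$. If $D(\theta',\theta)$ or $D(\theta,\theta')$ is nonzero, then $\theta'\sim\theta$, $D_{\theta'}=M(K)$, and $D(\theta',\theta)=hM(K)$ for some $h\in H$.
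\end{lemma}

\begin{proof}
The involution of $M(H)$ interchanges $D(\theta',\theta)$ and $D(\theta,\theta')$, so there is a nonzero $x\in D(\theta',\theta)$. Replacing $x$ by $|x|$, we may assume that $x\ge0$. Then $x^*x\in D_\theta=M(K)$, so $\supp(x)^{-1}\supp(x)\subseteq K$. Hence $x=hy$ with $h\in H$ and $y\in M(K)=D_\theta$. Since
\[
\theta'(g)x\theta(g)^{-1}=\big(\theta'(g)h\theta(g)^{-1}\big)\big(\theta(g)y\theta(g)^{-1}\big),
\]
(T1) shows that $\theta'\sim\theta$. Now apply \eqref{eq:equivalent}.
\end{proof}

When the diagonals are central, this gives a normal form for $u$.

\begin{proposition}\label{prp:central}
Let $Z$ be the centre of $H$, and let $(a_i,b_i)$ be a resolution with $D_{\theta_i}=M(Z)$ for all $i$. For $x\in M(H)$ and $g\in G$, put
\[
\Theta(x)=\sum_ia_ixb_i,\qquad\Theta'(x)=\sum_ib_ixa_i,\qquad m(g)=\Theta'(u_g).
\]
\begin{enumerate}
\item $P=(b_ia_j)$ is an idempotent matrix over $M(Z)$ whose Fourier transform has rank one everywhere. The map $\Theta$ is multiplicative, and $\Theta'\Theta=\mathrm{id}$.
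\item $m$ is multiplicative, $m(1)=1$, $u_ga_j=a_jm(g)$, and $u_g=\Theta(m(g))$.
\item There are nonzero orthogonal idempotents $e_I\in M(Z)$, indexed by the blocks and with sum $1$, such that
\[
\Lambda_I=\{(g,h):e_Im(g)\in hM(Z)\}
\]
is a subgroup of $G\times H$ projecting onto $G$. The map $c_I(g,h)=e_Im(g)h^{-1}$ from $\Lambda_I$ to $M(Z)$ is bounded and multiplicative.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\sum a_ib_i=1$, the matrix $P$ is idempotent, $a_j=\sum_ia_iP_{ij}$, and $b_i=\sum_jP_{ij}b_j$. By \eqref{eq:degree} and Lemma~\ref{lem:support}, $P$ is block diagonal with entries in $M(Z)$. Let $e_I$ be the trace of its block $P_I$.

If a product of two group elements is central, they commute. Hence $(xy)|_Z=(yx)|_Z$ for all $x,y\in M(H)$, and
\[
\sum_Ie_I=\tr P=\Big(\sum_ib_ia_i\Big)\Big|_Z=\Big(\sum_ia_ib_i\Big)\Big|_Z=1 .
\]
So $\widehat P$ has rank one at every point of $\widehat Z$. Taking Fourier transforms shows that the $e_I$ are orthogonal idempotents with $e_IP_I=P_I$. It also shows that $X=\tr(X)P$ for every matrix $X=PXP$ over $M(Z)$. For $i\in I$ we have $a_i=e_Ia_i$ and $b_i=e_Ib_i$, so $e_I\ne0$. As the entries of $P$ are central,
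\[
\Theta(x)\Theta(y)=\sum_{i,j}a_iP_{ij}xyb_j=\Theta(xy),\qquad\Theta'\Theta(x)=\tr(P^2)x=x .
\]
This proves (1).

The matrix $U(g)=(b_iu_ga_j)$ satisfies $PU(g)P=U(g)$. It is block diagonal because the $e_I$ are central. By \eqref{eq:degree} and Lemma~\ref{lem:support}, all entries of its $I$th block lie in a single space $hM(Z)$. Hence this block is $e_Im(g)P_I$, with $e_Im(g)\in hM(Z)$. Therefore $U(g)=m(g)P$, and
\[
u_ga_j=\sum_ia_iU(g)_{ij}=a_jm(g).
\]
It follows that $u_g=\Theta(m(g))$ and $m(g)m(g')=\sum_ib_iu_gu_{g'}a_i=m(gg')$. This proves (2). Part (3) follows because $e_Im$ is multiplicative and each $e_Im(g)$ is a nonzero measure on one coset of $Z$.
\end{proof}

\subsection{From cosets to a subgroup of \texorpdfstring{$G\times H$}{G x H}}
For general groups the diagonals need not be central, and we use a winding number in place of the trace.

\begin{proposition}\label{prp:subgroup}
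Suppose that $H$ is discrete, and let $K$ be the subgroup of elements with finite conjugacy class. Suppose that $u$ has a resolution with $D_{\theta_i}=\ell^1(K)$ for all $i$. Then there are a nonzero $x\in\ell^1(H)$ and a subgroup $\Sigma\le G\times H$, whose projection to $G$ has finite index, such that $\{u_gxh^{-1}:(g,h)\in\Sigma\}$ is relatively compact.
\end{proposition}

\begin{proof}
Fix a block $I$, of size $n$ and degree $\theta$. Let $a$ be the row $(a_i)_{i\in I}$ and $b$ the column $(b_i)_{i\in I}$. For $j\in I$ and $s\in G$, some $b_iu_sa_j$ is nonzero, and $\theta^s\sim\theta_i$ for any such $i$ by Lemma~\ref{lem:support}. So $G_1=\{s:\theta^s\sim\theta\}$ is a subgroup of finite index, and for $s\in G_1$ the matrix $U(s)=bu_sa$ satisfies $u_sa=aU(s)$. It follows that $U$ is multiplicative on $G_1$ and that $U(1)\ne0$.

Regard $U(s)$ as a summable function $H\to M_n(\mathbb C)$, using the operator norm on $M_n(\mathbb C)$. With $R_1=\sup_s\|U(s)\|\ge1$, we have $\|U(s)\|\ge1/R_1$. The set $\{U(s)\theta(s)^{-1}\}$ is tight, and $U(s)$ is supported on one coset of $K$ by Lemma~\ref{lem:support}. So we can choose $\phi(s)\in\supp U(s)$ such that $\phi(s)\theta(s)^{-1}$ takes finitely many values. Then $\{U(s)\phi(s)^{-1}\}$ is relatively compact in $M_n(\ell^1(K))$.

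Fix $\varepsilon>0$, sufficiently small in terms of $R_1$. Choose a finite subset of $K$ outside which every $U(s)\phi(s)^{-1}$ has mass less than $\varepsilon$, and let $K_1$ be its normal closure in $H$. Then $K_1$ is finitely generated, and its centraliser $C_H(K_1)$ has finite index in $H$. So $K_1$ has a central subgroup $B\cong\mathbb Z^d$ of finite index.

The matrix $U(st)=U(s)U(t)$ has mass less than $\varepsilon$ outside $K_1\phi(st)$, and at most $2R_1\varepsilon$ outside $K_1\phi(s)\phi(t)$. Its total mass is at least $1/R_1$, so these cosets coincide. Therefore
\[
\Lambda=\{(s,h):s\in G_1,\ h\in K_1\phi(s)\cap C_H(K_1)\}
\]
is a subgroup of $G\times H$. Its projection to $G$ has finite index, and it contains $\{1\}\times B$ as a central subgroup.

For $\gamma=(s,h)\in\Lambda$, let $c(\gamma)$ be the restriction of $U(s)h^{-1}$ to $K_1$. Since $h$ centralises $K_1$, we have $\|c(\gamma)c(\gamma')-c(\gamma\gamma')\|\le3R_1\varepsilon$. Put $Q=c(1)$ and $v(\gamma)=c(\gamma)+1-Q$. Then
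\[
v(1)=1,\qquad\|v(\gamma)\|\le3R_1,\qquad\|v(\gamma)v(\gamma')-v(\gamma\gamma')\|\le12R_1\varepsilon .
\]
As $\varepsilon$ is small, each $v(\gamma)$ is invertible with $\|v(\gamma)^{-1}\|\le6R_1$, and $v(\gamma)v(\gamma')$ lies in the same component of $\mathrm{GL}_n(\ell^1(K_1))$ as $v(\gamma\gamma')$.

Now $\ell^1(K_1)^n$ is a free module of finite rank over the central subalgebra $\ell^1(B)$. So each element of $\mathrm{GL}_n(\ell^1(K_1))$ has a determinant in $\ell^1(B)$. Its Fourier transform is a nonvanishing function on the torus $\widehat B$, and so is homotopic to a unique character of $\widehat B$. This defines a locally constant homomorphism $\mathrm{GL}_n(\ell^1(K_1))\to B$. Composing with $v$ gives a homomorphism $\kappa:\Lambda\to B$.

Since $\|Q^2-Q\|\le3R_1\varepsilon$ and $1-\varepsilon\le\|Q\|\le R_1$, functional calculus gives a nonzero idempotent $Q_0\in M_n(\ell^1(K_1))$ close to $Q$. For $\beta\in B$, the element $v(1,\beta)$ lies in the component of $Q_0\beta^{-1}+1-Q_0$. Hence $\kappa(1,\beta)=\beta^{-r}$, where $r\ge1$ is the rank of $Q_0$ over $\ell^1(B)$. Put $\Sigma=\ker\kappa$. Then $\Sigma\cdot(\{1\}\times B)$ has finite index in $\Lambda$, so the projection of $\Sigma$ to $G$ has finite index.

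For $(s,h)\in\Sigma$, write $h=\beta k\phi(s)$ with $\beta\in B$ and $k$ in a fixed finite transversal for $B$ in $K_1$. The elements $v(s,k\phi(s))$ form a relatively compact set and have bounded inverses, so they lie in finitely many components. Thus $\beta^r=\kappa(s,k\phi(s))$ takes finitely many values. The same is then true of $\beta$, and of $h\theta(s)^{-1}$. So we may take $x=a_j$ for any $j\in I$.
\end{proof}

\subsection{The diagonals of an isomorphism}\label{sec:iso}
From now on, $G$ and $H$ are second-countable locally compact groups and $\Phi:L^1(G)\to L^1(H)$ is an algebra isomorphism. The preceding results apply both to $g\mapsto\Phi(g)\in M(H)$ and to $g\mapsto\Phi(g)^\at\in M(H_\at)$.

\begin{lemma}\label{lem:onto}
Let $u$ be either of these two homomorphisms, and give $H$ the corresponding topology. Suppose that $a$ has an atom and that $\{u_ga\theta(g)^{-1}:g\in G\}$ is tight. Then $H=C\theta(G)$ for some compact $C$. Consequently, $D_\theta$ consists of the measures $x$ for which $\{hxh^{-1}:h\in H\}$ is tight.
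\end{lemma}

\begin{proof}
Let $\eta=a(\{h_0\})\ne0$. Choose a compact $C$ outside which each $u_ga\theta(g)^{-1}$ has mass at most $|\eta|/(2\|\Phi^{-1}\|)$. Suppose that $h\notin C\theta(G)$. In both cases $(\Phi(g)a)(\{h\})=(u_ga)(\{h\})$, which has modulus at most $|\eta|/(2\|\Phi^{-1}\|)$ for every $g$. With $\mu=\Phi^{-1}(hh_0^{-1})$, equation \eqref{eq:integral} gives
\[
|\eta|=\big|(\Phi(\mu)a)(\{h\})\big|=\Big|\int(\Phi(g)a)(\{h\})\,d\mu(g)\Big|\le|\eta|/2,
\]
which is impossible. The last statement follows because conjugating a tight set by a compact set gives a tight set.
\end{proof}

\begin{lemma}\label{lem:proper}
Let $0\ne x\in\ell^1(H_\at)$ and $L\subseteq G$. If $\{\Phi(g)^\at x:g\in L\}$ is relatively compact in $\ell^1(H_\at)$, then $L$ is relatively compact in $G$.
\end{lemma}

\begin{proof}
The norms $\|\Phi(g)^\at x\|$ are bounded below. So there are $\delta>0$ and a finite $F\subseteq H$ with $|\Phi(g)x|(F)\ge\delta$ for all $g\in L$. Take a resolution $(a_i,b_i)_{i\le n}$ for $g\mapsto\Phi(g)$ in $M(H)$, and write
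\[
\Phi(g)x=\sum_i\big(\Phi(g)a_i\theta_i(g)^{-1}\big)\,\theta_i(g)\,(b_ix).
\]
By tightness, there is a compact $C\subseteq H$ such that the $i$th summand has mass less than $\delta/n$ on $F$ whenever $\theta_i(g)\notin C$. So $L\subseteq\bigcup_i\theta_i^{-1}(C)$.

The set $\{\Phi(g)a_i:\theta_i(g)\in C\}$ is tight. Choose $f\in L^1(H)$ with $a_if\ne0$. By (T2), the translates of the nonzero function $\Phi^{-1}(a_if)$ by elements of $\theta_i^{-1}(C)$ form a relatively compact, and hence tight, subset of $L^1(G)$. By (T1), $\theta_i^{-1}(C)$ is relatively compact.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:Lie}}\label{sec:proofs}
In both proofs we put $u_g=\Phi(g)^\at$ and fix a resolution $(a_i,b_i)$ for $u$ in $\ell^1(H_\at)$. By Lemma~\ref{lem:onto}, each $D_{\theta_i}$ is $\ell^1(K)$, where $K$ is the subgroup of elements of $H$ with finite conjugacy class. The map $g\mapsto u_g$ is Borel from $G$ to $M(H)$.

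\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $x$ and $\Sigma$ from Proposition~\ref{prp:subgroup}. The closure $\Xi$ of $\{u_gxh^{-1}:(g,h)\in\Sigma\}$ is compact and does not contain $0$. Let
\[
\Sigma'=\{(g,h)\in G\times H:u_g\Xi h^{-1}=\Xi\}\supseteq\Sigma .
\]
If $(x_j)$ is dense in $\Xi$, then $u_g\Xi h^{-1}\subseteq\Xi$ exactly when $\inf_k\|u_gx_jh^{-1}-x_k\|=0$ for all $j$. So $\Sigma'$ is a Borel subgroup. Let $G_0$ and $H_0$ be its projections to $G$ and $H$. The group $N=\{h:(1,h)\in\Sigma'\}$ is normal in $H_0$, and is finite by (T1).

The subgroup $G_0$ has finite index. For $t$ in a transversal of $G/G_0$ and $s\in G_0$, choose $\theta(ts)$ with $(s,\theta(ts))\in\Sigma'$. Then $u_{ts}x\theta(ts)^{-1}\in u_t\Xi$, so Lemma~\ref{lem:onto} shows that $H_0\supseteq\theta(G)$ also has finite index. Both subgroups are analytic, and hence open.

Now $\Sigma'$ defines a surjective homomorphism $G_0\to H_0/N$ with Borel graph. It is therefore continuous, and it is open by the open mapping theorem. Its kernel $L=\{g:(g,1)\in\Sigma'\}$ is closed, and is compact by Lemma~\ref{lem:proper}.
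\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lie}]
A partition decomposes a group algebra as a finite direct sum of $^*$-ideals, so (3) implies (2). Clearly (2) implies (1).

Assume (1). Theorem~\ref{thm:main}, applied to $\Phi$ and to $\Phi^{-1}$, gives $\dim G=\dim H$. Since $H$ is connected, $K$ is the centre $Z$. So Proposition~\ref{prp:central} applies to $u$ in $\ell^1(H_\at)$, and we use its notation. By Theorem~\ref{thm:Cohen}(2), applied to the finitely many maps $c_I$, there is a finite subgroup $N\le Z$ such that each $p_\chi$, for $\chi\in\widehat N$, lies under one $e_I$, and
\[
m_\chi(g):=p_\chi m(g)\in H(p_\chi)\qquad\text{for all }g\in G.
\]
The homomorphism $m_\chi:G\to H(p_\chi)$ is Borel because $m(g)=\sum b_iu_ga_i$, and so it is continuous. Let $\pi_\chi:G\to H/N$ be its composite with the quotient map.

Choose $j$ such that $a=p_\chi a_j$ is nonzero. Then $u_ga=am_\chi(g)$, so $u_gah^{-1}\in\T a$ whenever $hN=\pi_\chi(g)$. By Lemma~\ref{lem:onto}, the image of $\pi_\chi$ has finite index. It is therefore open, and equals the connected group $H/N$. The kernel $F_\chi$ is compact by Lemma~\ref{lem:proper}, and discrete because $\dim G=\dim H$. So it is finite, and hence central in $G$.

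On $F_\chi$ we have $m_\chi(f)=\psi(f)p_\chi$ for a character $\psi$. Let $q_\chi$ be the basic idempotent of $(F_\chi,\psi)$. Then $\lambda gq_\chi\mapsto\lambda m_\chi(g)$ is a continuous homomorphism $G(q_\chi)\to H(p_\chi)$. It is the identity on $\T$ and covers the isomorphism $G/F_\chi\to H/N$. Thus $G(q_\chi)\cong_\T H(p_\chi)$.

The $p_\chi$ form a partition for $H$, and we must show that the $q_\chi$ form one for $G$. We have
\[
u_g=\sum_{i,\chi}a_im_\chi(g)b_i .
\]
The $a_i$ and $b_i$ are concentrated on countable sets, and each $\pi_\chi$ is finite-to-one. So for each $h\in H$ there are only countably many $g$ with $\Phi(g)(\{h\})\ne0$. By \eqref{eq:integral}, $\Phi(M_c(G))\subseteq M_c(H)$. The same argument applies to $\Phi^{-1}$. Hence $\Phi$ induces an isomorphism $\ell^1(G_\at)\to\ell^1(H_\at)$ of the quotient algebras, and this is the linear extension of $u$.

Extend $m$ linearly as well. Since $u=\Theta m$ is bijective and $\Theta$ is injective, $m$ is an isomorphism. The kernel of $p_\chi m$ is therefore $(1-m^{-1}(p_\chi))\ell^1(G_\at)$. On the other hand, $p_\chi m$ sends $q_\chi$ to $p_\chi$, and is injective on $q_\chi\ell^1(G_\at)$ because $G/F_\chi\to H/N$ is injective. So its kernel is also $(1-q_\chi)\ell^1(G_\at)$. Thus $q_\chi=m^{-1}(p_\chi)$, and the $q_\chi$ form a partition.
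\end{proof}

\begin{remark}
We comment on the scope of the two theorems.
\begin{itemize}
\item The kernels in Theorem~\ref{thm:main} cannot be omitted, even for compact connected semisimple groups; see Remark~\ref{rmk:examples}.
\item The converse of Theorem~\ref{thm:main} fails already for finite groups. We have an exact criterion only for connected Lie groups and for the groups of Theorem~\ref{thm:rigid}.
\item Proposition~\ref{prp:resolution} holds for every bounded group of invertible measures, but it says nothing when $H$ is compact. We do not obtain a description of all homomorphisms $L^1(G)\to M(H)$.
\end{itemize}
\end{remark}

\section{Applications}

\subsection{Groups determined by their group algebras}

\begin{corollary}
Let $G$ and $H$ be second-countable Lie groups such that $L^1(G)\cong L^1(H)$. Then their Lie algebras are isomorphic. If both groups are connected, then $G\cong H$ in each of the following cases:
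\begin{enumerate}
\item both are simply connected;
\item one of them has torsion-free centre.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, each Lie algebra is a quotient of the other. So they are isomorphic, and (1) follows. If $G$ has torsion-free centre, its only basic idempotent is $1$. Then $r=1$ and $p_1=1$ in Theorem~\ref{thm:Lie}(3). Hence $\T\times G\cong_\T\T\times H$, and $G\cong H$.
\end{proof}

Case (2) covers the simply connected solvable groups and the semisimple groups with trivial centre. For many noncompact groups, the resolution in $M(H)$ gives more: the other group need not be assumed connected or Lie, and we can describe the isomorphism itself.

\begin{theorem}\label{thm:rigid}
Let $G$ and $H$ be second-countable locally compact groups, and let $Z$ be the centre of $H$. Suppose that
\begin{enumerate}
\item[(a)] every $x\in M(H)$ for which $\{hxh^{-1}:h\in H\}$ is tight lies in $M(Z)$; and
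\item[(b)] $Z$ has no nontrivial compact subgroup.
\end{enumerate}
If $\Phi:L^1(G)\to L^1(H)$ is an algebra isomorphism, then $G\cong H$. If $Z$ is trivial, then there are an isometric isomorphism $\Phi_0:L^1(G)\to L^1(H)$ and an invertible $w\in M(H)$ such that $\Phi(f)=w\Phi_0(f)w^{-1}$ for all $f$.
\end{theorem}

\begin{proof}
Take a resolution $(a_i,b_i)$ for $u_g=\Phi(g)$ in $M(H)$, and let $J$ be the set of $i$ with $D_{\theta_i}=M(Z)$. Since $\sum a_i^\at b_i^\at=1$, some $a_i$ has an atom. So $J$ is nonempty by Lemma~\ref{lem:onto} and (a).

We show that $J$ contains every index. By \eqref{eq:degree} and Lemma~\ref{lem:support}, $b_iu_ga_j=0$ if exactly one of $i,j$ lies in $J$. Hence $e=\sum_{i\in J}a_ib_i$ satisfies $eu_g(1-e)=0=(1-e)u_ge$ for all $g$. So $e$ is an idempotent, and it is central by \eqref{eq:integral}. Moreover, $ea_j=a_j$ for $j\in J$ and $ea_j=0$ for $j\notin J$. The matrix $P=(b_ia_j)_{i,j\in J}$ is a nonzero idempotent over $M(Z)$ with $eP=P$. By (b), $\widehat Z$ is connected, so $\tr P$ is a positive integer multiple of $1$. Thus $e=1$. As all the $a_j$ are nonzero, $J$ contains every index.

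Proposition~\ref{prp:central} now applies, and there is just one block because $\widehat Z$ is connected. By Theorem~\ref{thm:Cohen}(1), $m(g)\in\T H$ for all $g$. Put $\Phi_0=\Theta'\Phi$. Integrating with \eqref{eq:integral} gives $\|\Phi_0\|\le1$ and $\Phi=\Theta\Phi_0$. So the injective endomorphism $\Theta$ of $L^1(H)$ is onto, and $\Phi_0=\Theta^{-1}\Phi$ is a contractive isomorphism. By Wendel's theorem, $\Phi_0$ is isometric and $G\cong H$.

If $Z$ is trivial, then $P$ is a scalar idempotent of rank one, say $P_{ij}=\beta_i\alpha_j$ with $\sum\alpha_i\beta_i=1$. Put $w=\sum\beta_ia_i$ and $w'=\sum\alpha_ib_i$. Then $a_j=\alpha_jw$ and $b_j=\beta_jw'$. Hence $ww'=\sum a_jb_j=1$, $w'w=\tr P=1$, and $\Theta(x)=wxw^{-1}$.
\end{proof}

\begin{corollary}
Let $H$ be a simply connected nilpotent Lie group, or $\mathrm{PGL}_n(k)$ with $n\ge2$ and $k$ a local field. Then every second-countable locally compact group $G$ with $L^1(G)\cong L^1(H)$ is isomorphic to $H$. Every automorphism of $L^1(\mathrm{PGL}_n(k))$ is an isometric automorphism followed by conjugation by an invertible measure.
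\end{corollary}

\begin{proof}
Each of these groups satisfies (b) and is a closed subgroup of some $\mathrm{SL}_d$ over a local field. In each of them, an element with relatively compact conjugacy class is central. In the nilpotent case, this holds because a bounded polynomial map is constant. In $\mathrm{PGL}_n(k)$, such elements form a normal subgroup that contains no transvection, and so this subgroup is trivial.

To verify (a), let $x\ge0$ have a tight set of conjugates, and let $V$ be the linear span of $\supp(x)$ in the space of $d\times d$ matrices. Suppose that the linear maps $y\mapsto hyh^{-1}$ are unbounded on $V$. After rescaling by scalars tending to $0$, a sequence of them converges to a nonzero linear map $T$ on $V$. Along this sequence the conjugates of each $y\in V\setminus\ker T$ tend to infinity. Tightness then forces $\supp(x)\subseteq\ker T$, contrary to the definition of $V$. So every point of $\supp(x)$ has relatively compact conjugacy class, and $x\in M(Z)$. Now apply Theorem~\ref{thm:rigid}.
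\end{proof}

\subsection{Compact connected Lie groups}
For compact groups, the condition in Theorem~\ref{thm:Lie} reduces to a finite computation. Let $G$ be a compact connected Lie group and $\iota:S\to[G,G]$ the universal cover. Let $X$ be the character group of the finite group $Z(S)$, and let $X(G)\le X$ consist of the characters trivial on $\ker\iota$. The group $\operatorname{Aut}(S)$ acts on $X$. Since $L^1(G)$ determines the Lie algebra, it is enough to compare groups with the same Lie algebra.

\begin{corollary}
Let $G$ and $H$ be compact connected Lie groups with the same Lie algebra, and let $k$ be the dimension of its centre.
\begin{enumerate}
\item If $k=0$, then $L^1(G)\cong L^1(H)$ if and only if $|O\cap X(G)|=|O\cap X(H)|$ for every $\operatorname{Aut}(S)$-orbit $O\subseteq X$.
\item If $k\ge1$, then $L^1(G)\cong L^1(H)$ if and only if $X(G)$ and $X(H)$ meet the same $\operatorname{Aut}(S)$-orbits.
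\end{enumerate}
\end{corollary}

\begin{proof}
Each $\xi\in X(G)$ defines a character of $\iota(Z(S))$, and the corresponding basic idempotents $q_\xi$ form a partition for $G$. For the basic idempotent $q$ of any pair $(F,\psi)$, let $X(q)\subseteq X(G)$ be the set of characters that agree with $\psi\iota$ on $\iota^{-1}(F)$. Then $\xi\in X(q)$ exactly when $q_\xi q\ne0$. So, as $q$ runs through a partition, the sets $X(q)$ cover $X(G)$. They are disjoint if $k=0$, because then $F\subseteq\iota(Z(S))$.

An isomorphism $G(q)\cong_\T H(p)$ lifts to the universal covers of the commutator subgroups. This gives an automorphism of $S$ carrying $X(q)$ to $X(p)$. The necessity of both conditions now follows from Theorem~\ref{thm:Lie}.

For sufficiency, suppose that $F\supseteq\iota(Z(S))$, and put $\xi=\psi\iota\in X$. The image of $\T\times S$ in $G(q)$ is isomorphic to $S(p_\xi)$, whose centre is $\T$. The identity component of the centre of $G(q)$ is a torus of dimension $k+1$, in which $\T$ has a complement. Therefore
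\[
G(q)\cong_\T S(p_\xi)\times\T^k,
\]
and this extension depends only on $k$ and the orbit of $\xi$. In case (1), the partitions indexed by $X(G)$ and $X(H)$ can thus be matched. In case (2), $\iota(Z(S))$ is contained with any prescribed index in a finite central subgroup of $G$. So $q_\xi$ splits into any prescribed number of basic idempotents, all with the same extension. The same holds for $H$, so we can again match the two partitions. Theorem~\ref{thm:Lie} completes the proof.
\end{proof}

\begin{remark}\label{rmk:examples}
Part (2) gives $L^1(\mathrm U(n))\cong L^1(\mathrm{SU}(n)\times\T)$, although the two groups are not isomorphic for $n\ge2$.

For a semisimple example, identify the centre of $\mathrm{SU}(2)^n$ with $\mathbb F_2^n$, so that a central subgroup is a binary linear code $C$. Then $X(\mathrm{SU}(2)^n/C)=C^\perp$, and the orbits are the sets of words of a given weight. By part (1) and the MacWilliams identity,
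\[
L^1(\mathrm{SU}(2)^n/C)\cong L^1(\mathrm{SU}(2)^n/C')
\]
if and only if $C$ and $C'$ have the same weight enumerator. The groups themselves are isomorphic only if the codes differ by a permutation of the coordinates. The codes spanned by $110000$, $001100$, $000011$ and by $110000$, $101000$, $111111$ both have weight enumerator $(1+t^2)^3$, but only in the first do the words of weight two have disjoint supports. This should be compared with Larsen's examples of distinct compact semisimple groups with the same representation degrees \cite{Lar}.
\end{remark}

\end{document}
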